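\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{fullpage,times}

\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mbox{\textsc{twt}}}
\newcommand{\prv}{\mbox{\textsc{twt-vs}}}
\newcommand{\alg}{\mbox{\textsc{Alg}}}
\newcommand{\aux}{\mbox{\textsc{aux}}}
\newcommand{\opt}{\mbox{\textsc{opt}}}
\newcommand{\price}{\mathit{price}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\pre}{\mathit{top}}
\newcommand{\val}{\mathit{val}}

\begin{document}

\title{An efficient approximation scheme for total weighted tardiness on a single machine}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We consider the classical problem of sequencing jobs on one machine so as to minimize their total weighted tardiness. The best ratio known in polynomial time was $4+\eps$. An approximation scheme was known only with quasi-polynomial running time and for inputs with quasi-polynomially bounded numbers. We present an efficient polynomial time approximation scheme (EPTAS) for arbitrary inputs. The problem is strongly NP-hard, so it has no fully polynomial scheme unless P=NP. Our scheme applies the shifting technique to the scale of the tardiness. This splits the instance into sub-instances that interact only through a volume of work, and we solve these without rounding any job size. We also extend the scheme to a machine of varying speed and to powers of the tardiness.
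\end{abstract}

\section{Introduction}
In the {\em total weighted tardiness problem} (\pr), also denoted $1||\sum w_jT_j$, there are $n$ jobs. Job $j$ has a size $p_j$, a weight $w_j$, and a due date $d_j$, which are non-negative integers given in binary. A schedule processes the jobs one after the other on a single machine, starting at time $0$. If job $j$ completes at time $C_j$, then its {\em tardiness} is $T_j=\max\{0,C_j-d_j\}$. The goal is to find a schedule that minimizes
\[ \sum_{j=1}^n w_jT_j . \]
We let $P=\sum_j p_j$, $W=\sum_j w_j$, and $L=\log(2+PW)$. For a set of jobs $A$, its total size is $p(A)$ and its total weight is $w(A)$.

A polynomial time approximation scheme (PTAS) provides, for each fixed $\eps>0$, a polynomial time algorithm whose output costs at most $1+\eps$ times the optimum. The scheme is {\em efficient} (an EPTAS) if its running time is $f(1/\eps)$ times a fixed polynomial in the input length, for a computable function $f$. It is {\em fully polynomial} (an FPTAS) if $f$ is a polynomial as well. A QPTAS is defined like a PTAS, with quasi-polynomial running time.

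Problem \pr\ is strongly NP-hard \cite{Law77,LRB77}, and hence it has no FPTAS unless P=NP. Several special cases do have one. The case of equal weights is NP-hard \cite{DL90}, and Lawler \cite{Law82} gave an FPTAS for it. Kellerer and Strusevich \cite{KS06} gave an FPTAS for a common due date, and Karakostas, Kolliopoulos, and Wang \cite{KKW12} did so for a fixed number of distinct due dates.

For the general problem, Cheng et al.~\cite{CNYL05} obtained the ratio $n-1$. Later progress came from the study of arbitrary non-decreasing cost functions of the completion times. Bansal and Pruhs \cite{BP14} obtained the first constant ratio, and Cheung et al.~\cite{CMSV17} improved it to $4+\eps$. For inputs with quasi-polynomially bounded numbers, H\"ohn, Mestre, and Wiese \cite{HMW18} obtained the ratio $e+\eps$ in quasi-polynomial time, and Antoniadis et al.~\cite{AHMVW17} obtained a QPTAS. Under a similar assumption, Armbruster, Rohwedder, and Wiese \cite{ARW26} gave a QPTAS for weighted tardiness with release dates and preemption. Thus, to the best of our knowledge, no ratio below $4$ was known for \pr\ in polynomial time, and the existence of a PTAS was open.

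Our main result is a deterministic EPTAS for \pr\ with running time
\[ 2^{O(1/\eps^6)}\cdot n\cdot L^{O(1)} . \]
We follow the approach of Levin's EPTAS for generalized extensible bin packing \cite{Lev19}. There, the shifting technique \cite{HM85} splits the input into sub-instances of bounded scale. Each sub-instance is solved for polynomially many values of the volume of work that it exchanges with the other scales, and a dynamic program combines the solutions. In \pr\ the relevant scale is the tardiness of a job, which is not part of the input. We therefore let every job take part in sub-instances of all scales, and these sub-instances form a tree.

The way in which a job is divided among the sub-instances comes from work on weighted flow time. Batra, Garg, and Kumar \cite{BGK18} cut the waiting time of a job into aligned pieces that are paid for separately. Rohwedder and Wiese \cite{RW21} showed that with a shifted hierarchical grid such a reduction loses only a factor of $1+\eps$, and our Lemma~\ref{shiftlem} is a version of their reduction for due dates. Both works also select jobs greedily by the ratio of size to weight. This line of work led to a PTAS for weighted flow time \cite{ARW23}.

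Two further difficulties have to be overcome. First, for flow time one may assume that the numbers are polynomially bounded \cite{FKL19}. We know of no such reduction for \pr, where a slight rounding of a size may turn an optimal cost of zero into a large one. Second, the exponent of our running time must not depend on $\eps$. We deal with both by keeping all volumes exact, rounding only weights and costs, and proving that each sub-instance has a near optimal solution with a short local description.

\paragraph{Paper outline.} Section~\ref{presec} rounds the weights and restates \pr\ as a covering problem. Section~\ref{shiftsec} applies the shifting technique and derives the EPTAS from an algorithm for the sub-instances. That algorithm is given in Section~\ref{auxsec}. Section~\ref{varsec} treats the variant with varying speed and powers of the tardiness.

\section{Preprocessing steps and a covering formulation\label{presec}}
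It is enough to obtain the ratio $1+O(\eps)$. We assume that $K=1/\eps$ is an odd integer with $K\geq 17$, and we let $M=2^K$. Then
\begin{equation}\label{Mbound}
M\geq 16K^2(K+1).
\end{equation}
Intervals of time and of positions, written $[a,b)$, consist of integers.

Jobs of size zero can be scheduled first, and jobs of weight zero can be scheduled last. So we assume that $p_j,w_j\geq 1$ for all $j$. We let $H=P$ be the {\em horizon}; the separate symbol is needed in Section~\ref{varsec}. Replacing $d_j$ by $\min\{d_j,H\}$ changes no tardiness, so we assume that $d_j\leq H$.

\begin{lemma}\label{roundlem}
At the loss of a factor of $1+\eps$ in the ratio, we may assume that for every $\gamma>0$ at most $K$ distinct weights $w$ satisfy $\gamma<w\leq 2\gamma$.
\end{lemma}
\begin{proof}
If $2^i\leq w_j<2^{i+1}$, we replace $w_j$ by the integer $2^i\lceil Kw_j/2^i\rceil$. It lies between $Kw_j$ and $(K+1)w_j$, so the cost of each schedule is multiplied by a factor between $K$ and $(1+\eps)K$. The new weights have the form $a2^{i'}$ for integers $a,i'$ with $K\leq a<2K$. For each $a$, only one number of this form is larger than $\gamma$ and at most $2\gamma$.
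\qed\end{proof}

From now on the weights, their sum $W$, and the optimal cost \opt\ refer to the rounded instance. The {\em demand} at an integer time $t$ is
\[ D(t)=\sum_{j:\,d_j\leq t}p_j-\max\{t,0\}. \]
It is at most $P$, it is non-positive outside $[0,H)$, and it is non-increasing on every interval that contains no due date. The next lemma is the standard covering view of the problem (see \cite{BP14,CMSV17}).

\begin{lemma}\label{coverlem}
Let $e_j\geq d_j$ be an integer for every job $j$. A schedule with $C_j\leq e_j$ for all $j$ exists if and only if
\begin{equation}\label{cover}
\sum_{j:\,d_j\leq t<e_j}p_j\ \geq\ D(t)\qquad\mbox{for every integer } t .
\end{equation}
In this case, sorting the jobs by $e_j$ gives such a schedule.
\end{lemma}
\begin{proof}
For $t<0$ both sides of \eqref{cover} are zero. For $t\geq 0$ the inequality says that the jobs with $e_j\leq t$ have total size at most $t$, and this is clearly necessary. If it holds for $t=e_j$, then job $j$ completes by time $e_j$ in the sorted order.
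\qed\end{proof}

\section{Using the shifting technique to obtain a tree of sub-instances\label{shiftsec}}
We try $K^2$ grids, one for each pair $\rho\in\{1,\ldots,K\}$ and $k\in\{0,\ldots,K-1\}$. The parameter $\rho$ shifts the scales, and $k$ shifts the time axis. Let $\Lambda$ be the least power of two that is at least $MH$, and let
\[ g_0=1,\qquad g_q=2^{\rho+(q-1)K}\ \ (q\geq 1),\qquad \sigma=\lfloor k\Lambda/K\rfloor-\Lambda . \]
The {\em cell} of level $q$ and index $i\in\mathbb{Z}$ is the interval $[\sigma+ig_q,\sigma+(i+1)g_q)$. A cell of level $q\geq1$ is partitioned into at least two and at most $M$ cells of level $q-1$, which are its {\em children}. Let $Q$ be the least level with $g_Q>\Lambda+H$, so $Q=O(L)$. The {\em root} is the cell of level $Q$ and index $0$. It contains the times $0,\ldots,H$.

Let $i_q(j)$ be the index of the cell of level $q$ that contains $d_j$. Consider a cell $X$ of level $q$ and index $i$.
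\begin{itemize}
\item If $q\geq 1$, then job $j$ is {\em active} in $X$ if $i\in\{i_q(j),i_q(j)+1\}$, and it is {\em old} for $X$ if $i\geq i_q(j)+2$.
\item If $q=0$, then job $j$ is {\em old} for $X$ if $i\geq i_0(j)$.
\end{itemize}
A job that is old for a cell is old for its children, and a job that is active in a cell is active in its parent. All jobs are active in the root. A cell contained in the root is {\em internal} if it has an active job. A child of an internal cell that is not itself internal is a {\em leaf}. These cells form a tree whose leaves partition the root. If $n_X$ is the number of jobs active in $X$, then the sum of $n_X$ over the internal cells is at most $2nQ$.

Every internal cell defines a sub-instance. Let $X$ be internal, of level $q$ and index $i$. Its children are $X_0,\ldots,X_{m-1}$ from left to right, where $m=g_q/g_{q-1}$. The {\em position} of an active job $j$ is
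\[ \delta_j=i_{q-1}(j)-im\ \in[-m,m). \]
Let $c=0$ if $q=1$, and $c=2$ otherwise. Then $j$ is old for $X_s$ exactly when $s\geq\delta_j+c$.

\begin{definition}
A {\em selection} $x$ for $X$ assigns to every active job $j$ an integer $x_j$ with $\delta_j\leq x_j\leq m$. Job $j$ {\em covers} the child $X_s$ if $\delta_j+c\leq s<x_j$, and $y_s(x)$ is the total size of the jobs that cover $X_s$. The {\em length} of $j$ is $g_{q-1}(x_j-\delta_j)$, and
\[ \price(x)=\sum_{j}w_j\cdot g_{q-1}(x_j-\delta_j). \]
A {\em plan} consists of a selection for every internal cell, and its price is the sum of their prices. It is {\em feasible} if for every time $t$ in the root, the sum of $y_s(x)$ over all internal cells $X$ and their children $X_s$ that contain $t$ is at least $D(t)$.
\end{definition}

The choices made for one job in different cells are unrelated. The next two lemmas show that plans nevertheless capture the problem.

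\begin{lemma}\label{soundlem}
A feasible plan can be converted into a schedule whose cost is at most the price of the plan.
\end{lemma}
\begin{proof}
Let $e_j$ be $d_j$ plus the largest length of $j$ in the plan. Suppose that $j$ covers a child $X_s$ of $X$, and let $t\in X_s$. Since $j$ is old for $X_s$, we have $t\geq d_j$. The cell in position $\delta_j$ starts no later than $d_j$, and $s<x_j$, so $t<e_j$. Moreover, $X_s$ is the largest cell that contains $t$ and for which $j$ is old. Hence $j$ is counted at most once at time $t$.

It follows that \eqref{cover} holds in the root, and it holds elsewhere because the demand there is non-positive. By Lemma~\ref{coverlem}, sorting by $e_j$ gives a schedule of cost at most $\sum_jw_j(e_j-d_j)$, which is at most the price.
\qed\end{proof}

\begin{lemma}\label{shiftlem}
For one of the $K^2$ grids there is a feasible plan of price at most $(1+19\eps)\cdot\opt$.
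\end{lemma}
\begin{proof}
Fix an optimal schedule, and let $I_j=[d_j,d_j+T_j)$. For every grid we define a plan as follows. Let $j$ be active in $X$. If $I_j$ meets a child $X_s$ for which $j$ is old, then we take the largest such $s$ and set $x_j=s+1$. Otherwise we set $x_j=\delta_j$.

Let $t\in I_j$. Job $j$ is old for the cell $\{t\}$ and is not old for the root. Let $X$ be the smallest cell containing $t$ for which $j$ is not old. As $t\geq d_j$, job $j$ is active in $X$, and it covers the child of $X$ that contains $t$. Thus the plan is feasible by Lemma~\ref{coverlem}.

A job with $T_j=0$ has length zero in every cell. Fix a job $j$ with $T=T_j\geq1$, and let $q$ satisfy $g_q\leq T<g_{q+1}$. Let $\gamma=g_q$ if $q\geq1$, and $\gamma=0$ otherwise. Let $\chi=1$ if $I_j$ meets two cells of level $q+1$, and $\chi=0$ otherwise. We bound the lengths of $j$ level by level.
\begin{itemize}
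\item At a level $r$ with $1\leq r\leq q$, the two cells in which $j$ is active contribute at most $g_r$ and $2g_r$. These levels contribute at most $4\gamma$ in total.
\item At level $q+1$, at most $1+\chi$ cells contribute. Each contributes at most the total length of the cells of level $q$ that meet $I_j$, and this is at most $T+2\gamma$.
\item A cell of level $r\geq q+1$ for which $j$ is old starts after time $d_j+g_r$, so it does not meet $I_j$. Hence the levels above $q+1$ contribute nothing.
\end{itemize}
Therefore the sum of the lengths of $j$ is at most
\begin{equation}\label{lengths}
T+\chi T+8\gamma .
\end{equation}

We now average over the grids. The values $\gamma$ and $g_{q+1}$ depend only on $\rho$. As $\rho$ varies, the non-zero values of $\gamma$ are distinct powers of two that are at most $T$, so the average of $\gamma$ is at most $2\eps T$. Similarly, the values of $g_{q+1}$ are distinct powers of two that exceed $T$, so the average of $T/g_{q+1}$ is at most $2\eps$.

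To bound $\chi$ we use the fact that $K$ is odd, as in Chan's shifted quadtrees \cite{Cha98}. Fix $\rho$ and let $g=g_{q+1}$. Since $g\leq MT\leq\Lambda$, the ratio $\Lambda/g$ is an integer power of two, and so it is coprime to $K$. Hence the $K$ sets $k\Lambda/K+g\mathbb{Z}$ partition the multiples of $g/K$. The cells of level $q+1$ start at the integer parts of the points of the $k$-th set. Thus $\chi=1$ only if this set has a point strictly between $d_j$ and $d_j+T$, which happens for at most $TK/g+1$ values of $k$. So the average of $\chi$ over $k$ is at most $T/g+\eps$, and its average over all grids is at most $3\eps$.

The average of \eqref{lengths} is therefore at most $(1+19\eps)T$. Multiplying by $w_j$ and summing over the jobs proves the lemma.
\qed\end{proof}

It remains to find a cheap feasible plan for a fixed grid. The selections of the proper ancestors of a cell supply the same volume to all times in that cell. Thus they affect its subtree through a single number, and this leads to the following auxiliary problem.

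An instance of \aux\ consists of an internal cell $X$ and non-increasing functions $h_0,\ldots,h_{m-1}$ from the non-negative integers to the non-negative rationals together with $\infty$. Each function can be evaluated in time $(KL)^{O(1)}$. The goal is to find a selection $x$ for $X$ that minimizes $\price(x)+\sum_s h_s(y_s(x))$. The following theorem is proved in Section~\ref{auxsec}.

\begin{theorem}\label{auxthm}
There is an algorithm \alg\ that, given an instance of \aux, finds in time $2^{O(K^6)}\cdot n_X\cdot L^{O(1)}$ a selection $x$ such that
\[ \price(x)+\sum_s h_s(y_s(x))\ \leq\ \min_{x'}\Big\{(1+9\eps)\cdot\price(x')+\sum_s h_s(y_s(x'))\Big\}, \]
where the minimum is over all selections for $X$.
\end{theorem}

The error is charged only to the price of the selection, so it does not accumulate along the tree. We first use this to derive the main result.

\begin{theorem}\label{mainthm}
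Problem \pr\ has an EPTAS with running time $2^{O(1/\eps^6)}\cdot n\cdot L^{O(1)}$.
\end{theorem}
\begin{proof}
Fix a grid. Let $X$ be a cell of the tree and let $z\geq0$ be an integer. We denote by $F_X(z)$ the least total price of selections for the internal cells contained in $X$ that supply at least $D(t)-z$ to every $t\in X$. It is $\infty$ if there are no such selections. The cheapest feasible plan has price $F_{\mathrm{root}}(0)$.

A leaf $X$ is a single time or contains no due date. So for a leaf, $F_X(z)=0$ if $z\geq D(\min X)$, and $F_X(z)=\infty$ otherwise. For an internal cell,
\begin{equation}\label{rec}
F_X(z)=\min_x\Big\{\price(x)+\sum_sF_{X_s}(z+y_s(x))\Big\}.
\end{equation}
We have $F_X(z)=0$ for $z\geq P$. Every finite value of $F_X$ is an integer that is at most $Z=4Wg_Q$, as the lengths of a job sum to at most $4g_Q$.

We replace $F_X$ by a step function with few steps, as in \cite{HKMOS09}. Let $\eta=\eps/Q$. The {\em targets} are $0$ and the powers $1,1+\eta,(1+\eta)^2,\ldots$ up to the first one that is at least $2Z$. There are $(KL)^{O(1)}$ targets. Going from the leaves to the root, we compute for every cell $X$ a non-increasing step function $G_X$ with the following properties, where $q$ is the level of $X$.
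\begin{enumerate}
\item[(a)] Every finite value $G_X(z)$ is a target, and we can recover selections as in the definition of $F_X(z)$ whose total price is at most $G_X(z)$.
\item[(b)] $G_X(z)\leq(1+9\eps)(1+\eta)^q\cdot F_X(z)$ for every $z$.
\end{enumerate}
Note that $(1+\eta)^Q\leq1+2\eps$ and $(1+9\eps)(1+2\eps)\leq2$.

For a leaf we let $G_X=F_X$. For an internal cell, define
\[ \Phi(z)=\min_x\Big\{(1+9\eps)\cdot\price(x)+\sum_sG_{X_s}(z+y_s(x))\Big\}. \]
This function is non-increasing. By \eqref{rec} and the properties of the children,
\begin{equation}\label{phibound}
F_X(z)\leq\Phi(z)\leq(1+9\eps)(1+\eta)^{q-1}\cdot F_X(z).
\end{equation}
In particular, $\Phi(z)$ is zero, infinite, or between $1$ and $2Z$.

Let $\val(z)$ be the objective value of the selection that \alg\ returns for the functions $h_s(y)=G_{X_s}(z+y)$. Then $\val(z)\leq\Phi(z)$, and so $\val(P)=0$. The function $\val$ need not be monotone. Still, for every target $\nu$, binary search finds $z_\nu\in\{0,\ldots,P\}$ such that $\val(z_\nu)\leq\nu$, and either $z_\nu=0$ or $\val(z_\nu-1)>\nu$. We store the selection found for $z_\nu$, and we define
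\[ G_X(z)=\min\{\nu:\ z_\nu\leq z\}, \]
where the minimum of the empty set is $\infty$.

To prove (a), suppose that $G_X(z)=\nu$. We use the selection $x$ stored for $z_\nu$, and we continue in each child $X_s$ with the volume $z+y_s(x)$. Since $z\geq z_\nu$ and the functions $G_{X_s}$ are non-increasing, the total price is at most $\val(z_\nu)\leq\nu$.

To prove (b), note that $z<z_\nu$ implies $\Phi(z)\geq\Phi(z_\nu-1)\geq\val(z_\nu-1)>\nu$. Hence $G_X(z)\leq\nu$ for every target $\nu\geq\Phi(z)$. This gives $G_X(z)\leq(1+\eta)\Phi(z)$, and (b) follows from \eqref{phibound}.

For every grid we recover a plan from $G_{\mathrm{root}}(0)$, and we convert the cheapest of these plans into a schedule. By Lemmas~\ref{roundlem}, \ref{soundlem}, and \ref{shiftlem}, the approximation ratio is at most
\[ (1+\eps)(1+19\eps)(1+9\eps)(1+2\eps)=1+O(\eps). \]
Every internal cell has at most $M$ children and requires $(KL)^{O(1)}$ calls to \alg. All numbers have $(KL)^{O(1)}$ bits. The running time follows from $\sum_Xn_X\leq2nQ$.
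\qed\end{proof}

\section{Approximating \aux\ via canonical selections\label{auxsec}}
Like the sub-instances in \cite{Lev19}, problem \aux\ has the block structure of an $n$-fold program. Every job makes one local choice, and at most $M$ global constraints define the volumes $y_s$. However, the coefficients of these constraints are the job sizes, which are unbounded and cannot be rounded, so the algorithms for $n$-fold programming do not suffice. Instead, we define a family of canonical selections, show that it contains a near optimal one, and optimize over it exactly.

Fix the cell $X$, and let
\[ \cost(x)=\price(x)/g_{q-1}=\sum_jw_j(x_j-\delta_j). \]
This is an integer between $0$ and $2MW$. The algorithm tries every power of two $\beta$ with $1\leq\beta\leq4MW$ as an estimate of the cost. Fix $\beta$, and let $\theta=\beta/M^2$.

\paragraph{The classes.} A job of weight larger than $\beta$ receives $x_j=\delta_j$, and we ignore it from now on. The jobs of weight at most $\theta$ form the {\em light class}, whose {\em unit} is $\theta$. The other jobs are partitioned into classes of equal weight, and the unit of such a class is this weight. By Lemma~\ref{roundlem}, there are at most $2K^2+1$ classes.

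We sort each class by non-increasing $p_j/w_j$, breaking ties by index. Let $A$ be a subset of a class with unit $u$, and let $\lambda\geq0$ be an integer. We denote by $\pre(A,\lambda)$ the shortest prefix of $A$ whose weight is at least $\lambda u$. If there is no such prefix, then $\pre(A,\lambda)=A$.

\begin{lemma}\label{toplem}
Let $B\subseteq A$ and $\Pi=\pre(A,\lceil w(B)/u\rceil)$. Then $p(\Pi)\geq p(B)$. In the light class $w(B)\leq w(\Pi)\leq w(B)+2\theta$, and in every other class $w(\Pi)=w(B)$.
\end{lemma}
\begin{proof}
In a class of equal weights, $|\Pi|=|B|$. In the light class, $w(\Pi)\geq w(B)$ by definition, and the rounding and the last job of the prefix each add at most $\theta$. In both cases $w(\Pi\setminus B)\geq w(B\setminus\Pi)$. The ratio $p_j/w_j$ of every job in $\Pi\setminus B$ is at least that of every job in $B\setminus\Pi$, so $p(\Pi\setminus B)\geq p(B\setminus\Pi)$.
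\qed\end{proof}

\paragraph{The windows.} Recall that $m$ is a power of two. A {\em window} is an interval of positions $v=[a,a+\ell)\subseteq[-m,m)$, where the {\em width} $\ell\leq m$ is a power of two that divides $a$. If $\ell<m$, then the {\em parent} of $v$ is the window of width $2\ell$ that contains it. We associate with $v$ a threshold, a range, and a set of endpoints:
\[ \tau_v=a+K(\ell-1),\qquad R_v=[a,a+2K\ell),\qquad E_v=\{e\in\ell\mathbb{Z}:\ \tau_v<e\leq\min\{m,a+2K\ell\}\}. \]
A {\em label} of $v$ specifies, for every class and every $e\in E_v$, an integer $\lambda_e$ between $0$ and $2M^2$. Since $|E_v|\leq2K$, a window has $2^{O(K^4)}$ possible labels.

Labels for all the windows define a selection as follows. Initially all jobs are {\em free}. We process the windows in order of non-increasing width, and in each window $v$ we treat every class separately. Let $A$ be the set of free jobs of the class whose position is in $v$. A job $j$ that belongs to $\pre(A,\lambda_e)$ for some $e\in E_v$ becomes {\em fixed at $v$}, and $x_j$ is the largest such $e$. The jobs that are free at the end receive $x_j=\delta_j$.

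A selection obtained in this way is {\em $\beta$-canonical}. The selection of cost zero is $\beta$-canonical for every $\beta$.

\begin{lemma}\label{canonlem}
Let $x'$ be a selection with $\beta/2<\cost(x')\leq\beta$. There is a $\beta$-canonical selection $x$ with $y_s(x)\geq y_s(x')$ for every $s$, and $\cost(x)\leq(1+9\eps)\cdot\cost(x')$.
\end{lemma}
\begin{proof}
Every job of weight larger than $\beta$ already has $x'_j=\delta_j$. We start with $x=x'$ and process the windows in the above order. At each window we modify $x$ and choose a label. The value of a fixed job is never changed again. We maintain the following invariant: after $v$ is processed, every free job whose position is in $v$ has $x_j\leq\tau_v$. A window of width one has $\tau_v=a$, so the jobs that remain free end with $x_j=\delta_j$, as required.

Consider a window $v=[a,a+\ell)$ and a class with unit $u$. Let $A$ be the set of free jobs of this class whose position is in $v$. Every job of $A$ has $x_j\leq a+2K\ell$. This is clear if $\ell=m$, and otherwise it follows from the invariant for the parent of $v$. Let
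\[ B=\{j\in A:\ x_j>\tau_v\}. \]
If $B$ is empty, then we set all $\lambda_e=0$ for this class and change nothing. Otherwise, let
\[ \Pi=\pre(A,\lceil w(B)/u\rceil),\qquad U=B\cup\Pi,\qquad b=a+3(\ell-1). \]
Every $j\in A$ satisfies $\delta_j\leq b\leq\tau_v<m$. We modify the values of the jobs of $U$ in two steps.

In the first step, we raise to $b$ every value that is smaller than $b$. We also round up the value of every job of $B$ to a multiple of $\ell$. Since $m$ and $a+2K\ell$ are multiples of $\ell$, the rounded values belong to $E_v$.

In the second step, we define for every integer $s\geq b$ the sets
\[ U_s=\{j\in U:\ x_j>s\},\qquad U'_s=\pre(U,\lceil w(U_s)/u\rceil). \]
The sets $U'_s$ shrink as $s$ grows, and $U'_s$ is empty whenever $U_s$ is empty. For every $j\in U$, we reset $x_j$ to the least $s\geq b$ with $j\notin U'_s$. Thus, for $s\geq b$, the jobs of $U$ with $x_j>s$ are now exactly those of $U'_s$.

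{\em No volume decreases.} The first step only raises values. The second step has no effect on a child $X_s$ with $s<b$, because all values in $U$ are at least $b$ both before and after it. For $s\geq b$, the condition $s\geq\delta_j+c$ holds either for all jobs of $U$ or for none. Indeed, if $\ell=1$ then these jobs have the same position, and if $\ell\geq2$ then $b\geq a+\ell+1\geq\delta_j+2$. Hence $y_s$ is unchanged, or it changes by $p(U'_s)-p(U_s)$, which is non-negative by Lemma~\ref{toplem}.

{\em The outcome is described by a label.} The set $\Pi$ is a prefix of both $U$ and $A$. Either its weight is at least $\lceil w(B)/u\rceil u$, or $\Pi=U=A$. So $\pre(U,\lambda)=\pre(A,\lambda)$ for every $\lambda\leq\lceil w(B)/u\rceil$.

Since $U_{\tau_v}=B$, we get $U'_{\tau_v}=\Pi$. Thus the jobs of $A$ whose new value exceeds $\tau_v$ are exactly those of $\Pi$. For $s>\tau_v$ we have $U_s=U_{s-1}$ unless $s\in E_v$, so these new values belong to $E_v$. For $e\in E_v$ we set $\lambda_e=\lceil w(U_{e-1})/u\rceil$. Then a job of $A$ has $x_j\geq e$ if and only if it belongs to $U'_{e-1}=\pre(A,\lambda_e)$. Hence these numbers fix exactly the jobs of $\Pi$, at their new values, and the invariant holds. We verify below that $\lambda_e\leq2M^2$.

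{\em The cost increases only slightly.} Let $S$ be the cost of the final selection. The first step increases the cost by at most
\[ 3(\ell-1)w(\Pi)+(\ell-1)w(B)\leq4(\ell-1)w(\Pi). \]
Every job of $\Pi$ is fixed with
\begin{equation}\label{fixedlen}
x_j-\delta_j\geq(\tau_v+1)-(a+\ell-1)=(K-1)(\ell-1)+1 .
\end{equation}
The sets $\Pi$ of different windows and classes are disjoint. So all the first steps together add at most $\frac{4}{K-1}S\leq5\eps S$.

Before the second step, the cost of the jobs of $U$ is $\sum_{j\in U}w_j(b-\delta_j)+\sum_{s\geq b}w(U_s)$. After it, the same expression holds with $U'_s$ in place of $U_s$. At most $2K\ell$ of the sets $U_s$ are non-empty. By Lemma~\ref{toplem}, the step adds at most $4K\ell\theta$ in the light class, and nothing in the other classes. The widths of all windows sum to at most $2M(K+1)$. By \eqref{Mbound}, all the second steps together add at most
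\[ 8K(K+1)M\theta\leq\eps\beta/2\leq\eps\cdot\cost(x'). \]

We conclude that $S\leq(1+\eps)\cost(x')+5\eps S$. As $\eps\leq1/17$, this gives $S\leq(1+9\eps)\cost(x')\leq2\beta$. Finally, \eqref{fixedlen} shows that $w(B)\leq w(\Pi)\leq S\leq2\beta$ for every window and class. Since $u\geq\theta$, every $\lambda_e$ is at most $2M^2$.
\qed\end{proof}

\paragraph{Finding the best canonical selection.} The number of windows may be exponential in $K$, so we do not enumerate all their labels at once. For $s\in[-m,m)$, let $V_s$ be the set of windows $v$ with $s\in R_v$. It contains at most $2K$ windows of each width, so $|V_s|\leq2K(K+1)$. The range of a window is contained in the range of its parent, and so $V_s$ is closed under taking parents.

The jobs fixed at a window $v$, and their values, depend only on the labels of $v$ and of its ancestors. Such a job covers only children $X_s$ with $s\in R_v$. Jobs that are never fixed cover nothing and cost nothing. Therefore the labels of $V_s$ determine the price of the jobs fixed at windows that start at $s$. If $s\geq0$, they also determine $y_s$.

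We build a layered graph with one layer for every $s\in[-m,m)$. The nodes of layer $s$ are the $2^{O(K^6)}$ ways of labeling $V_s$. An arc leads from a node to a node of the next layer if the two agree on their common windows. The cost of a node of layer $s$ is the price of the jobs fixed at windows that start at $s$, plus $h_s(y_s)$ if $s\geq0$.

Every window belongs to a non-empty set of consecutive layers. Hence the paths from the first layer to the last correspond to the labelings of all windows, and the cost of a path is the objective value of the resulting selection. A shortest path thus gives a best $\beta$-canonical selection. After the classes are sorted, the cost of a node is computed with $K^{O(1)}n_X$ arithmetic operations and at most one evaluation of a function $h_s$.

Algorithm \alg\ performs this computation for each of the $O(K+L)$ values of $\beta$ and returns the best selection found. Its running time is $2^{O(K^6)}\cdot n_X\cdot L^{O(1)}$. Let $x'$ attain the minimum in Theorem~\ref{auxthm}. If $\cost(x')=0$, then $x'$ is itself canonical. Otherwise Lemma~\ref{canonlem} applies for one of the values of $\beta$. Since the functions $h_s$ are non-increasing, the selection given by that lemma satisfies the required inequality, and hence so does the output of \alg. This proves Theorem~\ref{auxthm} and completes the proof of Theorem~\ref{mainthm}.

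\section{An EPTAS for varying speed and powers of the tardiness\label{varsec}}
In the variant \prv\ we are also given a non-decreasing integer valued function $\phi$ on $\{0,\ldots,P\}$ with $\phi(0)=0$, through an evaluation oracle. Its value $\phi(r)$ is the time at which the machine finishes $r$ units of work. This models changes of speed and periods of unavailability. Let $C_j$ be the total size of job $j$ and of the jobs before it. For a fixed integer $\alpha\geq1$, the goal is to minimize
\[ \sum_jw_jT_j^{\alpha},\qquad\mbox{where } T_j=\max\{0,\phi(C_j)-d_j\}. \]
Megow and Verschae \cite{MV18} gave a PTAS for the case in which all due dates are zero.

\begin{theorem}
For every fixed $\alpha$, problem \prv\ has an EPTAS.
\end{theorem}
\begin{proof}
We go through the changes in the proof of Theorem~\ref{mainthm}. Hidden constants may depend on $\alpha$, and $\eps$ is sufficiently small in terms of $\alpha$.

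The horizon is now $H=\max\{1,\phi(P)\}$, and $L=\log(2+PWH)$. For $t\geq0$ let $\psi(t)=\max\{r:\phi(r)\leq t\}$, which is computed by binary search, and for $t<0$ let $\psi(t)=0$. The demand is $D(t)=\sum_{j:\,d_j\leq t}p_j-\psi(t)$. It has the three properties listed in Section~\ref{presec}. Lemma~\ref{coverlem} holds with $\phi(C_j)$ in place of $C_j$, because $\phi(C_j)\leq e_j$ is equivalent to $C_j\leq\psi(e_j)$.

In the price of a selection, every length is raised to the power $\alpha$. Lemmas~\ref{roundlem} and~\ref{soundlem} are unaffected. In Lemma~\ref{shiftlem}, we write \eqref{lengths} as $(1+\xi)T$. Here $0\leq\xi\leq9$, and the average of $\xi$ is at most $19\eps$. The $\alpha$-th powers of the lengths of the job sum to at most
\[ (1+\xi)^\alpha T^\alpha\leq(1+\alpha10^{\alpha-1}\xi)T^\alpha . \]
So some grid has a feasible plan of price at most $(1+O(\eps))\cdot\opt$.

In Section~\ref{auxsec} we let $\cost(x)=\sum_jw_j(x_j-\delta_j)^\alpha$. We try values of $\beta$ up to $2(2M)^\alpha W$, set $\theta=\beta/M^{\alpha+1}$, and allow the numbers in a label to be as large as $2M^{\alpha+1}$. A window still has $2^{O(K^4)}$ labels. The two steps in the proof of Lemma~\ref{canonlem} are unchanged, and only their cost has to be bounded again.

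Fix a window and a class, and let $\hat c=\sum_{j\in U}w_j(x_j-a)^\alpha$. This is always an upper bound on the cost of the jobs of $U$. Throughout the two steps, $0\leq x_j-a\leq\min\{2K\ell,2M\}$. On this range, the slope of the $\alpha$-th power is at most $\mu=\alpha\min\{2K\ell,2M\}^{\alpha-1}$. Initially $\hat c$ exceeds the cost of $U$ by at most $\mu(\ell-1)w(U)\leq2\mu(\ell-1)w(\Pi)$. The first step increases $\hat c$ by at most $4\mu(\ell-1)w(\Pi)$. After it,
\[ \hat c=(b-a)^\alpha w(U)+\sum_{s\geq b}\big((s+1-a)^\alpha-(s-a)^\alpha\big)\,w(U_s). \]
So the second step increases $\hat c$ by at most $4\mu K\ell\theta$ in the light class, and does not change it in the other classes.

The cost therefore increases by at most $6\mu(\ell-1)w(\Pi)$, plus $4\mu K\ell\theta$ in the light class. The first term is zero for $\ell=1$. For $\ell\geq2$ we have $(K-1)(\ell-1)\geq2K\ell/5$, so by \eqref{fixedlen} this term is at most $6\alpha5^{\alpha-1}/(K-1)$ times the final cost of $\Pi$. The second terms sum to at most $\alpha(2M)^{\alpha-1}\cdot8K(K+1)M\theta=O(\eps\beta)$. Hence Lemma~\ref{canonlem} and Theorem~\ref{auxthm} hold with $1+O(\eps)$ in place of $1+9\eps$.

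The dynamic program of Theorem~\ref{mainthm} applies with this factor and with $Z=W(4g_Q)^\alpha$. It gives the ratio $1+O(\eps)$ in time $2^{O(1/\eps^6)}\cdot n\cdot L^{O(1)}$, including the calls to the oracle.
\qed\end{proof}

\end{document}
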